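\documentclass[11pt]{amsproc}

\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{plain}
\newtheorem*{restatemain}{Theorem~\ref{thm:main}}
\newtheorem*{restatecor}{Corollary~\ref{cor:main}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\dist}{dist}

\title{Higher property~(T) for $\Aut(F_n)$}
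\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $k$ and all sufficiently large $n$ the cohomology of $\Aut(F_n)$ with coefficients in any unitary representation vanishes in the degrees $1,\dots,k$.
The same holds for isometric representations on $L^p$-spaces, $1<p<\infty$, with a threshold for $n$ that depends on $p$.
As an application, the finite-index subgroups of $\Aut(F_n)$ are rationally acyclic in a range that grows with $n$, and $\Aut(F_n)$ is Frobenius stable for large $n$.
\end{abstract}

\maketitle

\section{Introduction}

By the Delorme--Guichardet theorem, a finitely generated group $\Gamma$ has Kazhdan's property~(T) precisely when $H^1(\Gamma,V)=0$ for all unitary representations $V$.
This is the first of a sequence of increasingly strong rigidity properties. Following Bader and Sauer \cite{BS1,BS2}, one says that $\Gamma$ has \emph{property $[\mathrm{T}_k]$} if $H^j(\Gamma,V)=0$ for $1\leq j\leq k$ and all unitary representations $V$.
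The main source of such vanishing results are lattices in semisimple groups, for which there is now also a theory with $L^p$-coefficients \cite{BBBS}.

For the automorphism groups of free groups the case $k=1$ is settled.
Property~(T) was proved for $\Aut(F_5)$ by Kaluba--Nowak--Ozawa \cite{KNO}, for $\Aut(F_n)$, $n\geq 6$, by Kaluba--Kielak--Nowak \cite{KKN}, and for $\Aut(F_4)$ by Nitsche \cite{N1}. It fails for $n=2,3$.
These proofs use the computer. For large $n$, proofs by hand were found by Nitsche \cite{N2} and by Sauer--Schesler \cite{SS}.
In higher degrees, Galatius \cite{Ga} proved stable vanishing for the trivial representation.
In view of these results, Bader and Sauer \cite{BS2} ask whether there is an (explicit) number $n_k$ such that $\Aut(F_n)$ has property $[\mathrm{T}_k]$ for $n\geq n_k$.
We prove that such a number exists, and we allow more general coefficients.

\begin{restatemain}
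Let $k\geq 1$ and $1<p<\infty$. There is a number $n(k,p)$ such that
\[H^j(\Aut(F_n),V)=0\qquad\text{for }1\leq j\leq k,\]
for all $n\geq n(k,p)$ and all linear isometric representations of $\Aut(F_n)$ on $L^p$-spaces $V$.
In particular, $\Aut(F_n)$ has property $[\mathrm{T}_k]$ for $n\geq n(k,2)$.
\end{restatemain}

To our knowledge, this is new for every $k\geq 2$, and for large $p$ it is new already for $k=1$. It has the following consequences.

\begin{restatecor}
\leavevmode
\begin{enumerate}
\item For $n\geq n(k,2)$, every finite-index subgroup $\Gamma<\Aut(F_n)$ satisfies $H^j(\Gamma,\mathbb{Q})=0$ for $1\leq j\leq k$.
\item For $n\geq n(2,2)$, the group $\Aut(F_n)$ is Frobenius stable.
\item For $n\geq n(1,p)$, every affine isometric action of $\Aut(F_n)$ on an $L^p$-space has a fixed point.
\end{enumerate}
\end{restatecor}

The result of \cite{N1} completes the proof that one can take $n(1,2)=4$.
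Our argument is asymptotic. It gives no explicit value for $n(k,p)$, and it says nothing new about any particular small rank. It takes the Kazhdan constants of \cite{KKN} as an input and needs no further computer calculation.

\medskip

The proof is an induction on $k$ that plays two estimates against each other.
In Section~\ref{sec:gluing} we show that the norm of a cohomology class of $\Aut(F_n)$ drops by at most a quasi-polynomial factor in $n$ when the class is restricted to a fixed subgroup $\Aut(F_m)$.
In Section~\ref{sec:small} we show that it drops by an exponential factor. For large $n$, the class must therefore be zero.

The second estimate is geometric. We place many markers on the graphs of Auter space, in such a way that in $k$-parameter families every cycle carries many of them. Each marker gives rise to a Kazhdan subgroup of $\Aut(F_n)$, and these subgroups commute. A K\"unneth argument then pushes the values of a cocycle into vectors that are fixed by most of these subgroups. Such vectors are nearly orthogonal to the vectors that carry the restricted class.

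Several tools come from earlier work. The use of angles between fixed subspaces goes back to Dymara--Januszkiewicz \cite{DJ}, and the telescoping in Lemma~\ref{lem:angle} is Nachtergaele's martingale method \cite{Na}. Vanishing for products and the passage to ultraproducts are used as in \cite{BRS,BS1}. The fact that a product of two Nielsen automorphisms can be conjugate to one of its factors, which we use in Lemma~\ref{lem:K}, is central to \cite{N2,SS}. For Kazhdan projections on Banach spaces see \cite{DN}.

\section{The setting}

Throughout, $p\in(1,\infty)$ and an upper bound $k_0$ for the cohomological degree are fixed. The letter $C$ denotes a positive constant that may change from line to line. It may depend on $p$ and $k_0$ and, once a set $B$ has been fixed, on $|B|$. It never depends on the representation or on the ambient rank.

\subsection{Preliminaries on \texorpdfstring{$\Aut(F_n)$}{Aut(Fn)}}
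We use the positive integers as \emph{letters}. For a finite set $A$ of letters, $F_A$ is the free group on $A$ and $G_A\coloneqq\Aut(F_A)$. For $A\subset A'$ we regard $G_A$ as the subgroup of $G_{A'}$ that preserves $F_A$ and fixes the other letters.
Let $E_{ab}$ be the automorphism that sends $a$ to $ab$ and fixes all other letters.
The generating set $S_A$ consists of the Nielsen automorphisms $a\mapsto ab^{\pm1}$, $a\mapsto b^{\pm1}a$ and the inversions $a\mapsto a^{-1}$. Each $s\in S_A$ involves at most two letters.

For disjoint sets $Z,B$ let $K_{Z,B}<G_{Z\cup B}$ be the pointwise stabilizer of $B$. It is generated by $G_Z$ and the $E_{za}$ with $z\in Z$, $a\in B$ (see \cite{W}). It is normalized by $G_B$, and it commutes with $K_{Z',B}$ if $Z\cap Z'=\emptyset$.

We rely on the following two results.

\begin{theorem}[\cite{KKN}]\label{thm:KKN}
If $|A|$ is sufficiently large, then every vector $v$ in a unitary representation $V$ of $G_A$ satisfies
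$\dist(v,V^{G_A})\leq C\sqrt{|A|}\cdot\max_{s\in S_A}\|sv-v\|$.
\end{theorem}

In \cite{KKN} this is proved for $\SAut(F_n)$ and the Nielsen automorphisms, as a lower bound for the spectral gap of the Laplacian that is linear in $n$. Averaging over one inversion gives the statement above.

\begin{theorem}[\cite{Ga}]\label{thm:Galatius}
$H_k(\Aut(F_m),\mathbb{Q})=0$ for $k\geq1$ and $m\geq 2k+2$.
\end{theorem}

\subsection{Preliminaries on \texorpdfstring{$L^p$}{Lp}-representations}
An \emph{$L^p$-representation} is a linear isometric action on a complex $L^p$-space. For $p=2$ these are the unitary representations, and real spaces can be complexified. The class of $L^p$-representations is closed under ultraproducts. For a countable group, every vector lies in an invariant subspace isometric to the $L^p$-space of a standard $\sigma$-finite measure space. See \cite[Section 2.2]{BBBS} for these facts.

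The next lemma lets us prove all estimates for projections in Hilbert spaces. Let $\theta\coloneqq2\min\{1/p,1-1/p\}$.

\begin{lemma}\label{lem:interpolation}
Let $V$ be an $L^p$-representation of a countable group $G$.
\begin{enumerate}
\item Every $\mu\in\C[G]$ acts on $V$ with norm at most $\|\mu\|_{\max}^\theta\|\mu\|_1^{1-\theta}$, where $\|\cdot\|_{\max}$ is the norm of the maximal $\mathrm{C}^*$-algebra.
\item Let $H<G$ be a Kazhdan group with finite symmetric generating set $S$, and let $\lambda$ be the spectral gap of $\Delta_H\coloneqq\sum_{s\in S}(s^{-1}-1)(s-1)$. There are a projection $P_H$ onto $V^H$, which is a norm limit of probability measures on $H$ and satisfies $P_Hh=P_H$ for $h\in H$, and a norm limit $\Delta_H^+$ of elements of $\C[H]$, such that
\[\Delta_H^+\Delta_H=\Delta_H\Delta_H^+=1-P_H,\qquad\|\Delta_H^+\|\leq 2/(\theta\lambda).\]
\item If the difference of two products of such projections has norm at most $\varepsilon$ in all unitary representations of $G$, then it has norm at most $2\varepsilon^\theta$ on $V$.
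\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{1)} We may assume that $p\neq2$ and that the measure space is standard. By the Banach--Lamperti theorem, $g\in G$ acts by $\xi\mapsto h_g\,r_g^{1/p}\,\xi\circ g^{-1}$, where $|h_g|=1$ and $r_g$ is a Radon--Nikodym derivative. Replacing $1/p$ by $z\in\C$ gives an analytic family of representations. They are isometric on $L^\infty$, $L^2$ and $L^1$ when $\operatorname{Re}z$ is $0$, $\frac12$ and $1$, respectively. Now apply Stein's interpolation theorem.

\textbf{2)} The probability measure $M\coloneqq1-\Delta_H/(4|S|)$ satisfies $\|M^i-M^j\|_{\max}\leq(1-\lambda/(4|S|))^j$ for $i\geq j$. By part 1), its powers converge on $V$ to a projection $P_H$ as required, and $\|M^j-P_H\|\leq2(1-\lambda/(4|S|))^{\theta j}$. Set $\Delta_H^+\coloneqq(4|S|)^{-1}\sum_{j\geq0}(M^j-P_H)$.

\textbf{3)} Replace each projection by the corresponding $M^j$, apply part 1), and let $j\to\infty$.
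\end{proof}

It follows that $P_HP_{H'}=P_{H'}P_H=P_{H'}$ for $H\leq H'$. In particular, $P_H$ does not depend on $S$ and commutes with the normalizer of $H$. We abbreviate $P_A\coloneqq P_{G_A}$. By Theorem~\ref{thm:KKN}, for large $A$ and $S=S_A$,
\begin{equation}\label{eqn:green}
\|\Delta_{G_A}^+\|\leq C|A|.
\end{equation}

\section{Three estimates for fixed subspaces}

In this section all representations are unitary, so $P_H$ is the orthogonal projection onto $V^H$.

\begin{lemma}\label{lem:angle}
Let $O,L,R$ be disjoint sets of letters, with $O$ sufficiently large. Then
\[\|P_{O\cup L}P_{O\cup R}-P_{O\cup L\cup R}\|\leq C\sqrt{|L||R|}\,/\,|O|.\]
\end{lemma}
\begin{proof}
Denote the left-hand side by $\beta(O;L,R)$. By taking adjoints, it is symmetric in $L$ and $R$.

First let $L=\{b\}$ and $R=\{a\}$, and put $A\coloneqq O\cup\{a,b\}$, $n\coloneqq|A|$. We may assume $V^{G_A}=0$. If $\tau$ is the transposition $(a\,b)$, then $\beta$ is the norm of the self-adjoint operator $P_{A\setminus a}\tau P_{A\setminus a}$. Let $u$ be a unit vector fixed by $G_{A\setminus a}$, and let $u_x\coloneqq(a\,x)u$ for $x\in A$. Then $u_x$ is fixed by $G_{A\setminus x}$, and $\langle u_x,u_y\rangle=\langle\tau u,u\rangle\eqqcolon\alpha$ for all $x\neq y$. Every $s\in S_A$ moves the mean $\bar u$ of the $u_x$ by at most $4/n$. Theorem~\ref{thm:KKN} gives
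\[0\leq\|\bar u\|^2=\tfrac1n+\big(1-\tfrac1n\big)\alpha\leq C/n,\]
so $|\alpha|\leq C/n$, as required.

In general, let $R_j$ consist of the first $j$ letters of $R$. The operator in the statement is the sum over $0\leq j<|R|$ of
\begin{multline*}
(P_{O\cup L\cup R_j}-P_{O\cup L\cup R_{j+1}})P_{O\cup R}\\
=(P_{O\cup L\cup R_j}P_{O\cup R_{j+1}}-P_{O\cup L\cup R_{j+1}})P_{O\cup R}.
\end{multline*}
The summands have orthogonal ranges. Hence
\[\beta(O;L,R)^2\leq\sum_j\beta(O\cup R_j;L,R_{j+1}\setminus R_j)^2.\]
Doing the same with $L$ reduces the claim to the first case.
\end{proof}

\begin{lemma}\label{lem:K}
Fix $B\neq\emptyset$. If $Z$ is sufficiently large, then $K\coloneqq K_{Z,B}$ has property~(T), and for every $Z'\subset Z$ with $|Z'|\geq|Z|/(2k_0+2)$ we have
\[\|P_{K_{Z',B}}P_Z-P_K\|\leq C|Z|^{-1/2}.\]
\end{lemma}
\begin{proof}
For $v\in V^{G_Z}$ let $D(v)\coloneqq\max_{a\in B}\|E_{za}v-v\|$, which does not depend on $z\in Z$. Choose distinct letters $y$ and $z_{a,j}$ in $Z'$, for $a\in B$ and $1\leq j\leq l$, where $l\geq|Z|/C$. Put
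\[g_j\coloneqq\prod_{a\in B}E_{z_{a,j}a},\qquad\bar v\coloneqq\frac1l\sum_jg_jv,\qquad v'\coloneqq P_Z\bar v.\]
We have $\|g_jv-v\|\leq|B|D(v)$, and so $\|v'-v\|\leq|B|D(v)$. Every $s\in S_Z$ commutes with all but at most two of the $g_j$. Hence $\|s\bar v-\bar v\|\leq4|B|D(v)/l$, and Theorem~\ref{thm:KKN} gives $\|v'-\bar v\|\leq C|Z|^{-1/2}D(v)$.

Now let $e\coloneqq E_{ya}$ and $i\neq j$. The automorphism $\gamma\colon y\mapsto yz_{a,i}^{-1}$ lies in $G_Z$, commutes with $g_j$, and satisfies $eg_i=\gamma g_i\gamma^{-1}$. Therefore $\langle eg_iv,g_jv\rangle=\langle g_iv,g_jv\rangle$, and symmetrically with $i$ and $j$ exchanged. It follows that the vectors $(e-1)g_jv=g_j(e-1)v$ are pairwise orthogonal, whence $\|e\bar v-\bar v\|\leq l^{-1/2}D(v)$. Altogether,
\[D(v')\leq C|Z|^{-1/2}D(v).\]

For large $Z$ the iterates of $v\mapsto v'$ thus converge to a $K$-invariant vector at distance at most $2|B|D(v)$ from $v$. Since $G_Z$ has property~(T), so does $K$. Applying the same bound to $v'$ gives $\|\bar v-P_K\bar v\|\leq C|Z|^{-1/2}\|v\|$. Finally, all $g_j$ lie in $K_{Z',B}$, so $P_{K_{Z',B}}v-P_Kv=P_{K_{Z',B}}(\bar v-P_K\bar v)$.
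\end{proof}

The third estimate is the source of exponential decay. For $B\subset A$ we call $g\in G_A$ \emph{transverse} if the $2|B|$ elements $a,g(a)$, $a\in B$, are distinct members of a basis of $F_A$. Equivalently, $F_B$ and $g(F_B)$ generate a free factor of rank $2|B|$.

\begin{lemma}\label{lem:transverse}
Fix $B\neq\emptyset$, let $A\supset B$ be sufficiently large, $n\coloneqq|A|$ and $K\coloneqq K_{A\setminus B,B}$. If $v\in V^K$ is a unit vector with $P_Av=0$, then $|\langle gv,v\rangle|\leq Ce^{-n/C}$ for every transverse $g\in G_A$.
\end{lemma}
\begin{proof}
The transverse elements form a single double coset of $K$, so $\alpha\coloneqq\langle gv,v\rangle$ is the same for all of them. Choose disjoint sets $X_a\subset A$, $a\in B$, of size $\lfloor n/|B|\rfloor$. Let $g\in G_A$ be a random automorphism such that $g(a)$ is the product, in increasing order, of a uniformly random nonempty subset of $X_a$. Let $g'$ be an independent copy, and let $s\in S_A\cup\{1\}$.

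Except with probability $Ce^{-n/C}$, the following holds for every $a\in B$: among the letters not involved in $s$, one occurs in $g(a)$ but not in $g'(a)$, and one occurs in $g'(a)$ but not in $g(a)$. Each of these $2|B|$ letters then occurs exactly once in the whole list of words $sg(a),g'(a)$, $a\in B$. Replacing each letter by the word containing it gives a basis of $F_A$, so $g'^{-1}sg$ is transverse.

Hence the expectation $\bar v$ of $gv$ satisfies $|\langle s\bar v,\bar v\rangle-\alpha|\leq Ce^{-n/C}$ for all $s\in S_A\cup\{1\}$. This gives $\|s\bar v-\bar v\|^2\leq Ce^{-n/C}$. Since $P_A\bar v=0$, Theorem~\ref{thm:KKN} shows $\|\bar v\|^2\leq Cne^{-n/C}$, and the case $s=1$ finishes the proof.
\end{proof}

\section{Going from large rank to bounded rank}\label{sec:gluing}

\subsection{A resolution with bounded supports}
To compare cohomology classes in different ranks we need resolutions in which every cell involves a bounded number of letters.

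\begin{lemma}\label{lem:resolution}
There is a set of \emph{cells} of dimensions $0,\dots,k_0+1$, each with a finite set of letters as its \emph{support}, such that the free $\C[G_A]$-modules $\cR_q(A)$ on the $q$-cells supported in $A$ form chain complexes with the following properties.
\begin{enumerate}
\item The sequence $\cR_{k_0+1}(A)\to\dots\to\cR_0(A)\to\C\to0$ is exact. There is only one $0$-cell, and its support is empty. For $A\subset A'$ the inclusion $\cR_*(A)\subset\cR_*(A')$ is a chain map.
\item Order-preserving bijections $A\to A'$ induce isomorphisms $\cR_*(A)\to\cR_*(A')$ that map cells to cells and are compatible with the inclusions.
\item There are finitely many cells with any given support, and there is a number $\rho$ such that all supports have at most $\rho$ letters.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct the cells with support $T=\{1,\dots,m\}$ by induction on $m$ and transport them to the other sets of size $m$. Let $\cR'$ be the complex of free $\C[G_T]$-modules on the cells whose support is a proper subset of $T$. The group $G_T$ acts properly and cocompactly on the contractible spine of Auter space \cite{HV}, so it is of type $\mathrm{FP}_\infty$ over $\C$. Hence $\cR'$ can be made exact by adding finitely many cells \cite[VIII.4]{Br}. It remains to show that no cells are needed when $m$ is large.

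The complex $\cR'$ is the sum of the subcomplexes $\C[G_T]\otimes_{G_{T\setminus i}}\cR_*(T\setminus i)$, $i\in T$. Their intersection over $i\in I$ is induced from $\cR_*(T\setminus I)$, so it resolves $\C[G_T/G_{T\setminus I}]$ up to degree $k_0$. By the Mayer--Vietoris spectral sequence, $\cR'$ has in degrees $\leq k_0$ the homology of the simplicial complex $\cL$ whose simplices are the pairs $(I,gG_{T\setminus I})$ with $\emptyset\neq I\subset T$.

Let $\cS_m$ be the complex of split partial bases. Its simplices are the sets $\{(g(i),g(F_{T\setminus i}))\mid i\in I\}$ for $g\in G_T$ and $I\subset T$. The connectivity of $\cS_m$ tends to infinity with $m$, by \cite[Section 6]{HV} and \cite[Section 5.2]{RWW}. The link of a simplex with $j$ vertices is $\cS_{m-j}$.
A simplex of $\cL$ is the same as a simplex of $\cS_m$ together with an injective labeling of its vertices by $T$. The preimage in $\cL$ of a closed simplex with $j$ vertices is therefore the $j\times m$ chessboard complex, which is $(j-2)$-connected for $m\geq2j-1$ \cite{BLVZ}.

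Quillen's fiber theorem \cite[Theorem 9.1]{Q} states that a poset mapping to a $q$-spherical poset is itself $q$-spherical, provided that over each element of height $h$ the lower fiber is $h$-spherical and the upper link is $(q-h-1)$-spherical. We apply it to the $(k_0+1)$-skeleta of $\cL$ and $\cS_m$ and find that $\cL$ is $k_0$-connected for large $m$.
\end{proof}

Let $V$ be an $L^p$-representation of $G_A$. The cochain space $\cC^q(A)\coloneqq\operatorname{Hom}_{G_A}(\cR_q(A),V)$ consists of the $V$-valued functions on the $q$-cells supported in $A$. We give it the supremum norm. The differential $d$ has norm at most $C$, and the complex computes $H^k(G_A,V)$ for $k\leq k_0$. For $f\in\cC^k(A)$ and $B\subset A$ we write
\[\dist_B(f)\coloneqq\begin{cases}\dist\big(f|_B,\,d\,\cC^{k-1}(B)\big)&\text{if }k\geq1,\\ \dist(f,V^{G_B})&\text{if }k=0,\end{cases}\]
where $f|_B$ is the restriction to the cells supported in $B$. If $f$ is a cocycle and $k\geq1$, then $\dist_B(f)$ depends only on the class of $f$ and on $|B|$, because permutations of the letters act trivially on $H^k(G_A,V)$.

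A function of $n\geq2$ is \emph{quasi-polynomial} if it is bounded by $\exp(C(\log n)^C)$. We will prove the following statement by induction on $k\leq k_0$.
\begin{enumerate}
\item[$(\mathrm{V}_k)$] There is a quasi-polynomial function $\kappa$ such that $\dist_A(f)\leq\kappa(|A|)\|df\|$ for all sufficiently large $A$, all $L^p$-representations of $G_A$ and all $f\in\cC^k(A)$.
\end{enumerate}
The statement $(\mathrm{V}_0)$ holds. Indeed, $\|sv-v\|\leq C\|dv\|$ for $s\in S_A$ by Lemma~\ref{lem:resolution}, so Equation~\ref{eqn:green} gives $\|v-P_Av\|\leq C|A|^3\|dv\|$.

\subsection{Gluing primitives}

\begin{proposition}\label{prp:gluing}
Let $1\leq k\leq k_0$ and assume $(\mathrm{V}_j)$ for $j<k$. Then there are a number $m_0$ and a quasi-polynomial function $\Lambda$ such that for $|A|\geq m\geq m_0$, all $L^p$-representations of $G_A$ and all $f\in\cC^k(A)$,
\[\dist_A(f)\leq\Lambda(|A|)\cdot\max_{B\subset A,\,|B|=m}\dist_B(f).\]
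\end{proposition}
\begin{proof}
Let $r\coloneqq\max\{\rho+1,2k+5\}$. Below we choose a small constant $\varepsilon<1/(2r)$, and $m_0$ is taken large in terms of it. Let $n\coloneqq|A|>m$. Pick disjoint sets $X_1,\dots,X_r\subset A$ of size $\min\{\lfloor\varepsilon n\rfloor,n-m\}$, and put $A_I\coloneqq A\setminus\bigcup_{i\in I}X_i$ for $I\subset\{1,\dots,r\}$. It suffices to prove
\begin{equation}\label{eqn:one-step}
\dist_A(f)\leq\Lambda'(n)\cdot\max_i\dist_{A_{\{i\}}}(f)
\end{equation}
with $\Lambda'$ quasi-polynomial, because at most $C\log n$ such steps lead to sets of size $m$.

Consider the spaces $\mathcal{E}^{j,q}\coloneqq\bigoplus_{|I|=j}\cC^q(A_I)$ with the supremum norm, the differential $d$, and the \v{C}ech differential $\delta\colon\mathcal{E}^{j,q}\to\mathcal{E}^{j+1,q}$. These two differentials commute. Since $r>\rho$, the support of every cell misses some $X_i$. So the rows are, cell by cell, augmented cochain complexes of simplices. This gives:
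\begin{enumerate}[label=(\alph*)]
\item $\delta$ is isometric on $\mathcal{E}^{0,q}=\cC^q(A)$, and for $j\geq1$ every $x\in\mathcal{E}^{j,q}$ lies within $C\|\delta x\|$ of $\delta\mathcal{E}^{j-1,q}$.
\end{enumerate}
We claim the same for the subcomplex $W^j\coloneqq\bigoplus_{|I|=j}V^{G_{A_I}}\subset\mathcal{E}^{j,0}$ in one degree:
\begin{enumerate}[label=(\alph*),start=2]
\item Every $x\in W^{k+1}$ lies within $C\|\delta x\|$ of $\delta W^k$.
\end{enumerate}
To see this, define $\delta'\colon W^{j+1}\to W^j$ by $(\delta'x)_I\coloneqq\sum_{i\notin I}\pm P_{A_I}x_{I\cup i}$, with the signs of $\delta$. Then $\square\coloneqq\delta\delta'+\delta'\delta$ is given by
\[(\square x)_I=(r-|I|)x_I+\sum_{i\in I}P_{A_{I\setminus i}}x_I+\sum_{I'}\pm(P_{A_I}P_{A_{I'}}-P_{A_{I\cap I'}})x_{I'},\]
where $I'$ runs over the sets obtained from $I$ by exchanging one element. By Lemmas~\ref{lem:angle} and~\ref{lem:interpolation}, the last sum has norm at most $2r^2(C\varepsilon)^\theta\|x\|$. We choose $\varepsilon$ so that this is at most $\|x\|/2$. Since $r-2|I|\geq1$ for $|I|\leq k+2$, the operator $\square$ is invertible on $W^{k+1}$ and $W^{k+2}$, with inverse of norm at most $2$. It commutes with $\delta$, so $x=\delta\delta'\square^{-1}x+\delta'\square^{-1}\delta x$. This proves (b).

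Let $\alpha$ be any number larger than the maximum in Equation~\ref{eqn:one-step}. We write $x\approx x'$ if $\|x-x'\|$ is at most $\alpha$ times a quasi-polynomial function of $n$. Put $u_0\coloneqq f$, and choose $u_1\in\mathcal{E}^{1,k-1}$ with $du_1\approx\delta u_0$. If $u_j\in\mathcal{E}^{j,k-j}$ satisfies $du_j\approx\delta u_{j-1}$, then $d\delta u_j\approx0$. For $j<k$, the statement $(\mathrm{V}_{k-j})$ then provides $u_{j+1}$ with $du_{j+1}\approx\delta u_j$. For $j=k$, the statement $(\mathrm{V}_0)$ provides $w\in W^{k+1}$ with $w\approx\delta u_k$. As $\delta w\approx0$, part (b) gives $w'\in W^k$ with $\delta w'\approx w$. We replace $u_k$ by $u_k-w'$. This does not change $du_k$, and now $\delta u_k\approx0$.

Next we descend. If $j\geq1$ and $\delta u_j\approx0$, then (a) gives $v\in\mathcal{E}^{j-1,k-j}$ with $\delta v\approx u_j$, and so $\delta(u_{j-1}-dv)\approx0$. We replace $u_{j-1}$ by $u_{j-1}-dv$, which does not change $du_{j-1}$, and continue. The last step yields $v\in\cC^{k-1}(A)$ with $\delta(f-dv)\approx0$. By (a) we get $f\approx dv$, which proves Equation~\ref{eqn:one-step}.
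\end{proof}

\section{Restricted classes are exponentially small}\label{sec:small}

In this section we fix $1\leq k\leq k_0$, $m\geq2k+2$ and $B\coloneqq\{1,\dots,m\}$. We let $A\coloneqq\{1,\dots,n\}$ with $n$ sufficiently large in terms of $m$, and we put $Z\coloneqq A\setminus B$ and $K\coloneqq K_{Z,B}$. Let $V$ be an $L^p$-representation of $G_A$. Bounded operators that commute with $G_B$, such as $P_Z$, $P_K$ and $P_A$, act on $\cC^*(B)$ and on $H^k(G_B,V)$.

\subsection{The vectors that carry a restricted class}

\begin{proposition}\label{prp:carrier}
Every cocycle $f\in\cC^k(A)$ satisfies
\[\dist_B(f)\leq2\dist_B\big((P_K-P_A)f\big).\]
\end{proposition}
\begin{proof}
Let $\eta\in H^k(G_B,V)$ be the class of $f|_B$. By Theorem~\ref{thm:Galatius} we have $P_A\eta=0$. The group $G_Z$ centralizes $G_B$, and $\eta$ is restricted from $G_A$, so $G_Z$ fixes $\eta$. Hence $(1-P_Z)\eta=\Delta_{G_Z}^+\Delta_{G_Z}\eta=0$.

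Split $Z$ into $k+1$ parts of almost equal size, and let $K_0,\dots,K_k$ be the corresponding subgroups $K_{Z',B}$. They commute, they are normalized by $G_B$, and they have property~(T) by Lemma~\ref{lem:K}. Let $V'$ be the range of $\prod_i(1-P_{K_i})$. We claim that $H^q(K_0\times\dots\times K_j,V')=0$ for $q\leq j\leq k$. For $j=0$ this is clear. Inductively, by the Hochschild--Serre spectral sequence, the only group left to consider is $H^j(K_0\times\dots\times K_{j-1},V')^{K_j}$. It vanishes because $\Delta_{K_j}$ is invertible on $V'$, commutes with the other factors, and annihilates $K_j$-invariant classes.

Consequently $H^k((\prod_iK_i)\rtimes G_B,V')=0$. As $\eta$ is restricted from this semidirect product, we get $\prod_i(1-P_{K_i})\eta=0$. Expanding the product and using $\eta=P_Z\eta$ gives
\[\eta-P_K\eta=-\sum_{\emptyset\neq J\subset\{0,\dots,k\}}(-1)^{|J|}\Big(\prod_{i\in J}P_{K_i}\cdot P_Z-P_K\Big)\eta.\]
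By Lemmas~\ref{lem:K} and~\ref{lem:interpolation}, the operator on the right has norm at most $\frac12$ for large $n$. The claim follows from the triangle inequality for $\dist_B$.
\end{proof}

\subsection{Markers in general position}
Let $\cK$ be the spine of Auter space for $F_B$ \cite{HV}. Its elements $x$ are pointed graphs with at most $3m$ edges and with an identification $\pi_1(x)=F_B$. One has $x\geq x'$ if $x'$ is obtained by collapsing a forest in $x$, and we then regard the edges of $x'$ as edges of $x$. The poset $\cK$ is contractible, and $G_B$ acts on it by changing the identification.
Let $T_x$ be the universal cover of $x$, with base point $o$. There are canonical $F_B$-equivariant collapse maps $T_x\to T_{x'}$ for $x\geq x'$, and canonical $\varphi$-equivariant isomorphisms $T_x\to T_{\varphi x}$ for $\varphi\in G_B$.

We let $G_B$ act diagonally, hence freely, on the set of pairs $\nu=(x,g)\in\cK\times G_B$, which we preorder by the first coordinate. The nerve of this preorder is contractible. So its chain complex $\mathcal{N}_*$, with basis the sequences $\nu_0\geq\dots\geq\nu_q$, is a free resolution of $\C$ over $\C[G_B]$. We write $x_j$ for the first coordinate of $\nu_j$.

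Put $N\coloneqq3m(k+1)(3k+2)$. Subdivide every edge of every $T_x$ into $2N+1$ \emph{segments}, and label the new vertices on each edge by $1,2,\dots,N,N,\dots,2,1$, in this order. A vertex with label $i$ is an \emph{$i$-slot}. Let $C_*(T_x)$ denote the cellular chain complex of the subdivided tree, and let $Y_*$ be the total complex of
\[\bigoplus_{\nu_0\geq\dots\geq\nu_a}C_*(T_{x_0})^{\otimes N}.\]
In the simplicial direction, the face that omits $\nu_0$ is composed with the collapse $T_{x_0}\to T_{x_1}$.
A \emph{cell} of $Y_*$ is a tuple $y=(\nu_0,\dots,\nu_a;\sigma_1,\dots,\sigma_N)$, where each $\sigma_i$ is a vertex or a segment of $T_{x_0}$. We think of $\sigma_i$ as the position of the $i$-th \emph{marker}. Up to orientation, $G_B$ permutes the cells freely.

The marker $i$ is \emph{active} in $y$ if $\sigma_i$ is an $i$-slot on an edge that survives in $T_{x_a}$, and if for all $j\neq i$ the closure of $\sigma_j$ avoids the orbit $F_B\sigma_i$. Let $I(y)$ be the set of active markers. If $y'$ occurs in $\partial y$, then $I(y)\subset I(y')$.
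We call $y$ \emph{good} if the edges of the graph $x_0$ that carry at most $k$ active markers form a forest.

\begin{lemma}\label{lem:markers}
There is an augmentation-preserving, $G_B$-equivariant chain map $\Psi\colon\cR_*(B)\to Y_*$, defined in degrees $\leq k$, whose image lies in the span of the good cells.
\end{lemma}
\begin{proof}
It suffices to construct such a map on $\mathcal{N}_*$. For every $\nu=(x,g)$ choose $i$-slots $\omega_i(\nu)\in T_x$, $1\leq i\leq N$, such that every edge of $x$ is hit by any $3m$ consecutive ones. We can do this equivariantly because the action is free.

For $x'\geq x$ the slot $\omega_i(\nu)$ has a unique preimage in $T_{x'}$. Given a sequence $\nu\geq\nu'\geq\dots$ below $x'$, we define a chain in $T_{x'}$ as follows: $\omega_i(\nu)$ is that preimage, $\omega_i(\nu,\nu')$ is the geodesic from $\omega_i(\nu)$ to $\omega_i(\nu')$, and $\omega_i$ is zero on longer sequences. Since $T_{x'}$ is a tree, this is a chain map, and it is compatible with collapses. Composing with the iterated Alexander--Whitney diagonal gives an equivariant chain map $\mathcal{N}_*\to Y_*$,
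\[(\nu_0,\dots,\nu_q)\longmapsto\sum_{a=a_0\leq a_1\leq\dots\leq a_N=q}(\nu_0,\dots,\nu_a)\otimes\bigotimes_{i=1}^N\omega_i(\nu_{a_{i-1}},\dots,\nu_{a_i}),\]
where all chains are taken in $T_{x_0}$.

Consider a cell that occurs on the right for $q\leq k$. At most $k$ of its markers are on segments. They divide the other markers into at most $k+1$ runs of consecutive indices. In each run we have $\sigma_i=\omega_i(\nu_j)$ for one fixed $j\geq a$. Some run has length at least $(N-k)/(k+1)\geq3m(3k+1)$, so it places at least $3k+1$ markers on every edge of $x_j$. These edges survive in $x_a$.
Markers sitting in their own slots do not deactivate each other, and a marker on a segment deactivates at most two others. So every edge of $x_j$ carries at least $k+1$ active markers. The remaining edges of $x_0$ form a forest.
\end{proof}

\subsection{Twisting at the markers}
Reserve the letters $u_i\coloneqq m+i$ and $\ell_i\coloneqq m+N+i$ for $1\leq i\leq N$. Choose disjoint sets $Z_1,\dots,Z_N\subset\{m+N+1,\dots,n\}$ with $\ell_i\in Z_i$ and $|Z_i|\geq n/(2N)$.

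Given a cell $y$, choose a vertex $o_j$ in the closure of each $\sigma_j$. Form a graph $\Theta$ from the subdivided graph $x_0$ by adding, for each $j$, an edge $e_j$ from the image of $o_j$ to the base point, and by adding a loop at the base point for each letter in $\{m+N+1,\dots,n\}$. We identify $\pi_1(\Theta)$ with $F_A$, where $u_j$ is the image of the geodesic $[o,o_j]$ followed by $e_j$.

For $i\in I(y)$ let $\varsigma_i$ be the segment of $T_{x_0}$ that ends at $\sigma_i$ and comes from the nearer end of its edge. For $w\in F_{Z_i}$ we define the \emph{twist} $t_i(y,w)\in G_A$. It is induced by the map of $\Theta$ that inserts the loop $e_iwe_i^{-1}$ at the end of the image of $\varsigma_i$ and fixes all other segments and edges. From this description, for distinct $i,j\in I(y)$:
\begin{enumerate}[label=(T\arabic*)]
\item $t_i(y,w)t_i(y,w')=t_i(y,ww')$, and $\psi t_i(y,w)\psi^{-1}=t_i(y,\psi(w))$ for $\psi\in G_{Z_i}$.
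\item $t_i(y,w)$ commutes with $G_{Z_j}$ and with all $t_j(y,w')$.
\end{enumerate}
There is also a formula. For a vertex $o'$ of $T_{x_0}$ let $\mu(o')$ be the product of the elements $(gu_iwu_i^{-1}g^{-1})^{\pm1}$ over the translates $g\varsigma_i$, $g\in F_B$, crossed by $[o,o']$. The factors are taken in the order of crossing, and the sign is given by the direction. Then $t_i(y,w)$ fixes all letters $>m+N$ and acts by
\begin{equation}\label{eqn:twist}
\gamma\mapsto\mu(\gamma o)\gamma\quad(\gamma\in F_B),\qquad u_j\mapsto\mu(o_j)u_j.
\end{equation}
Since $i$ is active, no $\sigma_j$ is a translate of $\varsigma_i$, so the formula does not depend on the choice of the $o_j$. It is also unchanged by collapses that do not affect the edge of $\sigma_i$, and it is natural under $G_B$. Hence:
\begin{enumerate}[label=(T\arabic*),start=3]
\item $t_i(y',w)=t_i(y,w)$ if $y'$ occurs in $\partial y$, and $\varphi t_i(y,w)\varphi^{-1}=t_i(\varphi y,w)$ for $\varphi\in G_B$.
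\end{enumerate}
For $i\in I(y)$ and $s\in G_{Z_i}$ we put
\[s^y\coloneqq t_i(y,\ell_i)\,s\,t_i(y,\ell_i)^{-1},\qquad H_i(y)\coloneqq\{s^y\mid s\in G_{Z_i}\}.\]
By (T2), the Kazhdan groups $H_i(y)$, $i\in I(y)$, commute with each other.

\begin{lemma}\label{lem:generic}
If $y$ is good and $I\subset I(y)$ omits at most $k$ elements, then
\[\Big\|(P_K-P_A)\prod_{i\in I}P_{H_i(y)}\Big\|\leq Ce^{-n/C}.\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:interpolation} we may assume that $V$ is unitary. Choose a maximal tree of $x_0$ that contains all edges with at most $k$ active markers. Each of the other $m$ edges carries a marker from $I$. By shrinking $I$, we may assume that it consists of exactly one marker on each of these edges. Passing to the adjoint, we have to bound $\|\prod_{i\in I}P_{H_i(y)}v\|$ for a unit vector $v\in V^K$ with $P_Av=0$.

For $w=(w_i)_{i\in I}$ write $t(w)\coloneqq\prod_it_i(y,w_i)$. Let $(\gamma_i)_{i\in I}$ be the basis of $F_B$ given by the maximal tree. The loop $\gamma_i$ passes the marker $i$ once and no other marker from $I$. So
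\[t(w)(\gamma_i)=g_iu_iw_i^{\pm1}u_i^{-1}g_i^{-1}\gamma_i\qquad\text{for some }g_i\in F_B.\]
If each $w_i$ is primitive in $F_{Z_i}$, it follows that $t(w)$ is transverse.

Now let $w_i$ be the product, in increasing order, of a uniformly random nonempty subset of $Z_i$. Choose $\psi\in\prod_{i\in I}G_{Z_i}$ with $\psi(\ell_i)=w_i$, and put $h\coloneqq t(\ell)\psi t(\ell)^{-1}\in\prod_{i\in I}H_i(y)$. Since $\psi$ fixes $v$, (T1) and (T2) give $hv=t(\ell)t(w)^{-1}v$. For an independent copy $h'$ we thus have
\[\langle hv,h'v\rangle=\langle t(w'w^{-1})v,v\rangle.\]
If $w_i\neq w_i'$, then some letter occurs exactly once in $w_i'w_i^{-1}$, which is therefore primitive. This holds for all $i$ except with probability $Ce^{-n/C}$. By Lemma~\ref{lem:transverse}, the expectation of $hv$ has norm at most $Ce^{-n/C}$. It has the same image as $v$ under $\prod_{i\in I}P_{H_i(y)}$.
\end{proof}

\subsection{Pushing a cocycle into fixed vectors}

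\begin{proposition}\label{prp:decay}
Every cocycle $f\in\cC^k(A)$ satisfies
\[\dist_B\big((P_K-P_A)f\big)\leq Ce^{-n/C}\|f\|.\]
\end{proposition}
\begin{proof}
Let $Y'\subset Y_*$ be a subcomplex that contains the image of $\Psi$ and is spanned by finitely many $G_B$-orbits of cells of dimension $\leq k$. Neither $\Psi$ nor $Y'$ depends on $n$.

\textbf{1)} We first thicken $Y'$ by attaching a circle for each generator of each $H_i(y)$, together with the products of these circles. Consider the symbols $[y;\bs]$, where $y$ is a cell of $Y'$, $J\subset I(y)$, and $\bs=(s_i)_{i\in J}$ with $s_i\in S_{Z_i}$. Such a symbol has degree $\dim y+|J|$, and $G_B$ acts on the symbols through $y$. Let $\cD_*$ be the free $\C[G_A]$-module induced from their span, with
\[\partial[y;\bs]\coloneqq[\partial y;\bs]+(-1)^{\dim y}\sum_{i\in J}(-1)^{|\{j\in J\mid j<i\}|}\,(s_i^y-1)\,[y;\bs\setminus s_i].\]
By (T3), and because the $H_i(y)$ commute, this is well defined and satisfies $\partial^2=0$. The symbols with $J=\emptyset$ give a copy of $Y'$ inside $\cD_*$. We give the cochains on $\cD_*$ the supremum norm over the symbols.

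\textbf{2)} Next we transfer $f$ to $\cD_*$. Let $T(\bs)$ consist of $\{1,\dots,m+2N\}$ and the letters involved in $\bs$. By Equation~\ref{eqn:twist}, all group elements in $\partial[y;\bs]$ lie in $G_{T(\bs)}$. By induction on the degree we can thus construct an augmentation-preserving chain map $\Phi\colon\cD_*\to\cR_*(A)$ in degrees $\leq k+1$ with $\Phi[y;\bs]\in\cR_*(T(\bs))$.
Up to the action of $G_B$ and order-preserving bijections of the sets $T(\bs)$, the symbols of degree $\leq k+1$ belong to a finite list of types that does not depend on $n$. By Lemma~\ref{lem:resolution} we can make one choice for each type. Then $\tilde f\coloneqq f\circ\Phi$ is a cocycle with $\|\tilde f\|\leq C\|f\|$.

The map $\Phi\circ\Psi$ is chain homotopic to the inclusion $\cR_*(B)\subset\cR_*(A)$ in degrees $\leq k$. So if $\tilde f'$ is any cocycle cohomologous to $\tilde f$, then $\tilde f'\circ\Psi$ is cohomologous to $f|_B$.

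\textbf{3)} For a cell $y$ and $M\subset I(y)$ let
\[\Pi^y_M\coloneqq\prod_{i\in M}(1-P_{H_i(y)})\prod_{i\in I(y)\setminus M}P_{H_i(y)}.\]
These are complementary projections of norm at most $2^N$ that commute with all $H_i(y)$. Put $V_y\coloneqq\sum_{|M|\leq k}\Pi^y_MV$. If $y'$ occurs in $\partial y$, then $V_{y'}\subset V_y$.

For fixed $y$, the functions $\bs\mapsto g(\bs)\in V$ form a cochain complex, the \emph{column} over $y$. Its differential $d^y=\sum_{i\in I(y)}d_i$ is dual to the second term of $\partial$. We claim that if $|M|>k$, then every $d^y$-closed $g$ of degree $\leq k$ with values in $\Pi^y_MV$ has a primitive of norm at most $n^C\|g\|$. In degree $0$ this means $g=0$.

For $i\in M$ define $(h_ig)(\bs)\coloneqq0$ if $i\in J$, and otherwise
\[(h_ig)(\bs)\coloneqq\pm\Delta^+_{H_i(y)}\sum_{s_i\in S_{Z_i}}\big((s_i^y)^{-1}-1\big)\,g(\bs\cup s_i),\]
with the sign of the corresponding term of $d_i$. By Equation~\ref{eqn:green}, $\|h_i\|\leq n^C$. The map $h_i$ anticommutes with $d_j$ for $j\neq i$. Hence the chain map $1-d^yh_i-h_id^y$ equals $1-d_ih_i-h_id_i$. It preserves the index set $J$, and it vanishes on the components with $i\notin J$. The composition of these maps over $k+1$ elements $i\in M$ is therefore zero in degrees $\leq k$. Each factor changes a closed cochain $g$ by $d^yh_ig$, and the claim follows.

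\textbf{4)} We now modify $\tilde f$ by coboundaries until $\tilde f[y;\bs]\in V_y$ for all symbols of degree $k$. Suppose that this holds when $\dim y<a$, and let $\dim y=a$. The cocycle equation expresses $d^y\tilde f[y;\cdot]$ through the values of $\tilde f$ over $\partial y$, which lie in $V_y$. So $\Pi^y_M\tilde f[y;\cdot]$ is $d^y$-closed for $|M|>k$. By part 3), these components have primitives. We choose them for one $y$ in each orbit, extend equivariantly, and subtract the coboundary of their sum from $\tilde f$. This achieves our goal for $\dim y=a$, changes nothing for $\dim y<a$, and multiplies the norm by at most $n^C$.

After $k+1$ steps we have a cocycle $\tilde f'$, cohomologous to $\tilde f$, with $\|\tilde f'\|\leq n^C\|f\|$ and $\tilde f'[y;\emptyset]\in V_y$ for all $k$-cells $y$. If $y$ is good, Lemma~\ref{lem:generic} shows that $P_K-P_A$ has norm at most $Ce^{-n/C}$ on $V_y$. Since the image of $\Psi$ involves only good cells,
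\[\|(P_K-P_A)\,\tilde f'\circ\Psi\|\leq Cn^Ce^{-n/C}\|f\|.\]
By part 2), the cocycle on the left is cohomologous to $(P_K-P_A)f|_B$.
\end{proof}

\section{Application to \texorpdfstring{$\Aut(F_n)$}{Aut(Fn)}}

It remains to compare the estimates of the last two sections.

\begin{theorem}\label{thm:main}
Let $k\geq 1$ and $1<p<\infty$. There is a number $n(k,p)$ such that
\[H^j(\Aut(F_n),V)=0\qquad\text{for }1\leq j\leq k,\]
for all $n\geq n(k,p)$ and all linear isometric representations of $\Aut(F_n)$ on $L^p$-spaces $V$.
In particular, $\Aut(F_n)$ has property $[\mathrm{T}_k]$ for $n\geq n(k,2)$.
\end{theorem}
\begin{proof}
We show $(\mathrm{V}_k)$ for all $k\leq k_0$. This suffices, since $k_0$ was arbitrary: for large $A$, the statement $(\mathrm{V}_{k-1})$ implies that $d\,\cC^{k-1}(A)$ is closed, and $(\mathrm{V}_k)$ implies that it is dense in the space of $k$-cocycles.

We already know $(\mathrm{V}_0)$. Let $k\geq1$ and assume $(\mathrm{V}_j)$ for $j<k$. Take $m_0$ and $\Lambda$ from Proposition~\ref{prp:gluing}, put $m\coloneqq\max\{m_0,2k+2\}$, and let $B\subset A$ be as in Section~\ref{sec:small}. For a cocycle $f\in\cC^k(A)$, Propositions~\ref{prp:gluing}, \ref{prp:carrier} and~\ref{prp:decay} give
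\[\dist_A(f)\leq\Lambda(n)\dist_B(f)\leq C\Lambda(n)e^{-n/C}\|f\|.\]
Taking the infimum over all cocycles cohomologous to $f$, we may replace $\|f\|$ by $\dist_A(f)$. Since $\Lambda$ is quasi-polynomial, there is an $m_1\geq m_0$ such that $\dist_A(f)=0$ for all $k$-cocycles $f$, in all $L^p$-representations, whenever $|A|\geq m_1$.

Now fix a set $B'$ of size $m_1$. We claim that $\dist_{B'}(f)\leq C\|df\|$ for all $L^p$-representations of $G_{B'}$ and all $f\in\cC^k(B')$. Otherwise there are representations $V_i$ and cochains $f_i$ with $\dist_{B'}(f_i)=1$, $\|f_i\|\leq2$ and $\|df_i\|\to0$. There are only finitely many cells, so the $f_i$ define a cocycle $f$ with values in an ultraproduct of the $V_i$, and $\dist_{B'}(f)\geq1$. This contradicts the previous paragraph.

Applying Proposition~\ref{prp:gluing} once more, now with $m_1$ in place of $m$, we obtain $\dist_A(f)\leq C\Lambda(|A|)\|df\|$ for all $f\in\cC^k(A)$ with $|A|\geq m_1$. This is $(\mathrm{V}_k)$.
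\end{proof}

Recall that a group is \emph{Frobenius stable} if every sequence of maps into finite-dimensional unitary groups that is asymptotically multiplicative in the unnormalized Hilbert--Schmidt norm is asymptotically close, in that norm, to a sequence of homomorphisms.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item For $n\geq n(k,2)$, every finite-index subgroup $\Gamma<\Aut(F_n)$ satisfies $H^j(\Gamma,\mathbb{Q})=0$ for $1\leq j\leq k$.
\item For $n\geq n(2,2)$, the group $\Aut(F_n)$ is Frobenius stable.
\item For $n\geq n(1,p)$, every affine isometric action of $\Aut(F_n)$ on an $L^p$-space has a fixed point.
\end{enumerate}
\end{corollary}
\begin{proof}
\textbf{1)} By Shapiro's lemma, $H^j(\Gamma,\C)=H^j(\Aut(F_n),\ell^2(\Aut(F_n)/\Gamma))$.

\textbf{2)} A finitely presented group whose second cohomology vanishes for all unitary representations is Frobenius stable \cite{DGLT}.

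\textbf{3)} This is a restatement of the vanishing of $H^1$.
\end{proof}

The group $\Aut(F_n)$ has a nonzero $\ell^2$-Betti number in degree $2n-2$ \cite{GN}. So $n(k,2)$ must grow at least linearly in $k$. Our proof does not come close to this lower bound, and we do not know whether the dependence on $p$ is necessary.

\begin{question}
Can $n(k,2)$ be chosen linear in $k$? Can $n(k,p)$ be chosen independently of $p$?
\end{question}

\end{document}
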